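\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{co}{Corollary}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\e{\varepsilon}
\def\pf{\noindent{\bf Proof: \ }}
\def\endpf{\hfill\vrule height6pt width6pt depth0pt\medskip}

\title{Superspaces with an Unconditional Basis in $L_p$, $2<p<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Figiel, Johnson and Schechtman found $n$-dimensional subspaces of $L_\infty$ whose superspaces with a good unconditional basis are all exponentially large. We prove that in $L_p$, $2<p<\infty$, such superspaces can require dimension $\exp(n^{c/\log\log n})$. The same is true in every Banach space of nontrivial type which fails cotype $q$ for some $q>2$.
\end{abstract}

\section{Introduction}

A theorem of Pe\l czy\'nski and Rosenthal \cite{pr} says that, given $K>1$, every $n$-dimensional subspace $E$ of $L_p$ lies in a subspace $F\subset L_p$ which is $K$-isomorphic to $\ell_p^m$, with $m$ bounded in terms of $n$ and $K$. One can take $m=\exp(O(n\log n))$. If $p<\infty$ and we only want to embed $E$ in $\ell_p^m$, a polynomial $m$ is enough (\cite{blm}). It is an old problem how large $m$ must be when $E$ has to stay in place; see \cite{fjs1} and \cite{js} for background. For $p=1$ and $p=\infty$ the answer is exponential (\cite{fjs1}). For $p=\infty$ it remains exponential if $F$ is merely required to have some $K$-unconditional basis (\cite[Theorem 21]{fjs2}). That proof finds a large $\ell_\infty^k$ in $F$, so it does not apply in spaces of finite cotype. For $2<p<\infty$ the published lower bounds known to us are polynomial. The standard one, $m\ge cn^{p/2}$, comes from a Euclidean $E$ (\cite{bdgjn}) and disappears once all unconditional bases are allowed.

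We show that for $2<p<\infty$ there is no polynomial, or even quasi-polynomial, bound, whatever unconditional basis is used. For a real Banach space $X$ let $m_X(n,K)$ be the least $m$ (possibly $\infty$) with the following property. For every $E\subset X$ with $\dim E\le n$ there are a finite dimensional space $Z$ with a $1$-unconditional basis and operators $v:E\to Z$, $u:Z\to X$ such that $uv$ is the inclusion, $\|u\|\|v\|\le K$ and ${\rm rank}\,u\le m$. This is a quantitative form of the local unconditional structure of Gordon and Lewis \cite{gl}. An $m$-dimensional superspace with a $K$-unconditional basis gives such a factorization. Our result is that for each fixed $K$ and all large $n$,
\[
m_X(n,K)\ge\exp\big(n^{c/\log\log n}\big)
\]
whenever $X$ has nontrivial type and fails cotype $q$ for some $q>2$. Here $c>0$ depends only on $X$. For $K=n^{o(1)}$ the bound we get is still superpolynomial. We do not close the gap to the exponential upper bound, and we do not estimate $m_{L_p}$ for $p<2$.

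The proof also applies to the uniform approximation property. Let $k_X(n,K)$ be the least $m$ such that every $E\subset X$ with $\dim E\le n$ is fixed pointwise by an operator on $X$ of norm at most $K$ and rank at most $m$. Johnson and Pisier \cite{jp} proved that $k_X(n,K)=O(n)$ for some $K$ exactly when $X$ is a weak Hilbert space. We obtain that {\em any} Banach space for which $k_X(n,K)$ is at most quasi-polynomial for some $K$ has type $2-\e$ and cotype $2+\e$ for all $\e>0$.

The subspace $E$ is built from the characters lying in the leaves of a tree of vector spaces over a finite field. The tree resembles the recursive hashing in Nisan's generator \cite{n}. Moving a trace-like quantity through many levels with a small loss at each is the scheme of Enflo \cite{e} and Szankowski \cite{sz1,sz2}; Lafforgue and de la Salle \cite{ls} make such steps using finite geometries. The use of stable variables in Lemma \ref{lm:stable} is taken from factorization theory (\cite{m}), and the interpolation in Lemma \ref{lm:step} is the Stein--Tomas argument in its finite field form (\cite{mt}).

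\section{The main result}

Three known theorems serve to pass from $L_p$ to general spaces. The first collects results of Maurey and Pisier; see \cite{p} and \cite[Chapters 13, 14]{djt}.

\begin{thm}\label{thm:pisier}
A space with no finite cotype contains $2$-isomorphic copies of $\ell_\infty^N$ for all $N$. A space $X$ has nontrivial type if and only if it is $K$-convex, that is, the Rademacher projections are uniformly bounded on $L_2(\{-1,1\}^M;X)$. In this case $X$ has finite cotype, $X^*$ has nontrivial type, and $X$ has type $s$ if and only if $X^*$ has cotype $s'=s/(s-1)$.
\end{thm}

The second is Maurey's theorem on summing operators together with Pietsch domination; see \cite[Theorem 11.14 and Chapter 2]{djt}.

\begin{thm}\label{thm:maurey}
If $Y$ has cotype $q$ and $q<r<\infty$, then for every finite set $G$ and every operator $\alpha:\ell_\infty(G)\to Y$ there is a probability $\lambda$ on $G$ with $\|\alpha f\|\le C\|\alpha\|\|f\|_{L_r(\lambda)}$ for all $f$. The constant $C$ depends only on $q$, $r$ and the cotype constant of $Y$.
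\end{thm}

The third is recent. It is needed only for the estimate on $k_X$, and only when $X$ has trivial type.

\begin{thm}{(\cite{o})}\label{thm:cc}
If $X$ has the approximation property and both $X$ and $X^*$ have finite cotype, then $X$ is $K$-convex.
\end{thm}

Fix $1<s<2$ and put
\[
t=\frac{s+2}2,\qquad \theta=\frac2t-1=1-\frac2{t'},\qquad d=\lceil 4/\theta\rceil.
\]
The letter $C$ denotes constants which depend only on $s$ and, when there is one, on the Banach space. Finite sets carry the uniform probability unless another one is indicated, and $\E$ is the average.

Let $\F$ be a field whose cardinality $Q$ is a power of $2$, let $L$ be a positive integer, and let $V_0$ be a vector space over $\F$ of dimension $\lceil e^{L/(2d)}\rceil$. Let $G$ be the dual of the additive group $V_0$. The characters $\chi_\gamma$, $\gamma\in V_0$, of $G$ take the values $\pm1$. For a linear functional $\phi$ on $L_s(G)$ we abbreviate $\phi(\chi_\gamma)$ to $\phi(\gamma)$, so that $\phi$ is also a function on $V_0$.

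Given a finite family $(\phi_k)$ of such functionals, call nonnegative weights $a=(a_k)$ {\em admissible} if
\begin{equation}\label{eq:adm}
\sum_k a_k|\phi_k(f)|\le\|f\|_{L_s(G)}\qquad\mbox{for all } f.
\end{equation}
The family $(\phi_k)$ is fixed until the end of Corollary \ref{co:tree}.

\begin{lm}\label{lm:stable}
Let $a$ be admissible, let $\Gamma$ be a finite vector space over $\F$ and let $\rho:\Gamma\to V_0$ be linear. Then
\[
\sum_k a_k\|\phi_k\circ\rho\|_{L_{t'}(\Gamma)}\le\sum_k a_k\|\widehat{\phi_k\circ\rho}\|_{\ell_t}\le C.
\]
\end{lm}

\pf The first inequality is Hausdorff--Young. For a character $\psi$ of $\Gamma$ put $f_\psi=\E_{A\in\Gamma}\,\psi(A)\chi_{\rho A}$, so that $\widehat{\phi_k\circ\rho}(\psi)=\phi_k(f_\psi)$. Each $b\in G$ determines a character $A\mapsto\chi_{\rho A}(b)$ of $\Gamma$, and $f_\psi$ is the indicator of the set of those $b$ which determine $\psi$. These sets partition $G$. Let $\zeta_\psi$ be independent copies of a symmetric $t$-stable variable $\zeta$. By (\ref{eq:adm}),
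\[
\E|\zeta|\sum_k a_k\|\widehat{\phi_k\circ\rho}\|_{\ell_t}
=\E\sum_k a_k\Big|\phi_k\Big(\sum_\psi\zeta_\psi f_\psi\Big)\Big|
\le\E\Big\|\sum_\psi\zeta_\psi f_\psi\Big\|_s\le(\E|\zeta|^s)^{1/s}.
\]
The last quantity is finite since $s<t$.
\endpf

For every subspace $V\subset V_0$ put $Y=\F^{\lceil\dim V/d\rceil}$ and fix a linear surjection $\pi:\F^d\otimes Y\to V$. The {\em children} of $V$ are the spaces
\[
V_H=\pi(H\otimes Y),
\]
indexed by the $(d-1)$-dimensional subspaces $H$ of $\F^d$. The next lemma compares $V$ with its children. It is important that the weights may depend on the child.

\begin{lm}\label{lm:step}
Suppose that $a^H$ is admissible for every $H$, and that the weights $a_k=(\E_H(a_k^H)^2)^{1/2}$ are admissible as well. Then
\[
\E_H\sum_k a_k^H\|\phi_k\|_{L_2(V_H)}\le\sum_k a_k\|\phi_k\|_{L_2(V)}+CQ^{-\theta/8}.
\]
\end{lm}

\pf Let $\Gamma$ be the space of $d\times d$ matrices over $\F$. Let $g_j$ be the density of the uniform probability on the matrices of rank $j$, and put $g=g_{d-1}-g_d$. We first show that for every $f:\Gamma\to\R$,
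\begin{equation}\label{eq:st}
|\E_A\,g(A)f(A)^2|\le 6Q^{-1}\|\hat f\|_{\ell_t}^2.
\end{equation}
A random matrix is invertible with probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$. With probability at least $1/(4Q)$ its first $d-1$ rows are independent and span the last one. Hence $|g|\le4Q$.

The characters of $\Gamma$ are $A\mapsto\psi_0({\rm tr}\,BA)$, $B\in\Gamma$, where $\psi_0$ is a fixed nontrivial character of $\F$. Since $g$ depends only on the rank, $\hat g(BS)=\hat g(B)$ for all invertible $S$. If $B\neq0$, the matrices $BS$ take at least $Q^d-1$ different values, so Parseval's identity gives
\[
|\hat g(B)|\le4Q(Q^d-1)^{-1/2}\le6Q^{1-d/2}.
\]
Also $\hat g(0)=0$. Thus convolution with $\hat g$ has norm at most $6Q^{1-d/2}$ from $\ell_1$ to $\ell_\infty$, and at most $4Q$ on $\ell_2$. By the Riesz--Thorin theorem its norm from $\ell_t$ to $\ell_{t'}$ is at most $6Q^{1-\theta d/2}\le6/Q$. This proves (\ref{eq:st}).

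For $y=(y_1,\dots,y_d)\in Y^d$ define a linear map $\rho_y:\Gamma\to V$ by
\[
\rho_yA=\pi\Big(\sum_{j=1}^d A_j\otimes y_j\Big),
\]
where $A_1,\dots,A_d$ are the columns of $A$. For fixed $A$ with range $R$, the map $y\mapsto\rho_yA$ is linear and onto $\pi(R\otimes Y)$. So for random $y$ the point $\rho_yA$ is uniform in $V$ if $A$ is invertible, and uniform in $V_H$ if $A$ has range $H$.

Let $N_k(y)$ be the average of $\phi_k(\rho_yA)^2$ over the invertible $A$, and let $N_k^H(y)$ be its average over the $A$ with range $H$. Then
\begin{equation}\label{eq:means}
\E_yN_k=\|\phi_k\|_{L_2(V)}^2,\qquad \E_yN_k^H=\|\phi_k\|_{L_2(V_H)}^2,
\end{equation}
and by Jensen's inequality
\begin{equation}\label{eq:high}
\E_y(N_k^H)^{t'/2}\le\|\phi_k\|_{L_{t'}(V_H)}^{t'}.
\end{equation}
Put $S_k(y)=\|\widehat{\phi_k\circ\rho_y}\|_{\ell_t}$. Every $H$ is the range of the same number of matrices, so (\ref{eq:st}) gives
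\begin{equation}\label{eq:local}
\E_HN_k^H(y)\le N_k(y)+6Q^{-1}S_k(y)^2.
\end{equation}

Lemma \ref{lm:stable} controls only the first moment of $S_k$, so we truncate before averaging (\ref{eq:local}). Let $\Omega_k=\{y:\ S_k(y)\le Q^{1/4}\E_yS_k\}$. This set does not depend on $H$, and its complement has probability at most $Q^{-1/4}$. Apply H\"older's inequality on the complement. With (\ref{eq:means}) and (\ref{eq:high}) this yields
\[
\|\phi_k\|_{L_2(V_H)}\le(\E_y1_{\Omega_k}N_k^H)^{1/2}+Q^{-\theta/8}\|\phi_k\|_{L_{t'}(V_H)}.
\]
By the Cauchy--Schwarz inequality in $H$ and (\ref{eq:local}),
\begin{align*}
\E_H\,a_k^H(\E_y1_{\Omega_k}N_k^H)^{1/2}
&\le a_k(\E_y1_{\Omega_k}\E_HN_k^H)^{1/2}\\
&\le a_k\|\phi_k\|_{L_2(V)}+\sqrt6\,Q^{-1/4}a_k\E_yS_k.
\end{align*}
Summing over $k$ gives the inequality of the lemma with the error term
\[
\sqrt6\,Q^{-1/4}\,\E_y\sum_ka_kS_k(y)+Q^{-\theta/8}\,\E_H\sum_ka_k^H\|\phi_k\|_{L_{t'}(V_H)}.
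\]
Both sums are at most $C$ by Lemma \ref{lm:stable}, applied to $a$ and $\rho_y$ for the first, and to $a^H$ and the inclusion of $V_H$ for the second.
\endpf

Starting from $V_0$ and taking children $L$ times we get a tree. Its nodes are the sequences $\omega=(H_1,\dots,H_j)$, $0\le j\le L$, and each carries a subspace $V_\omega$. If $\dim V=D>2d^2$, then
\[
\dim V_H\le(d-1)(D/d+1)\le(1-1/(2d))D.
\]
So the spaces at the leaves have dimension at most $2d^2$. A node has at most $Q^d$ children, and therefore the union $\Lambda$ of the spaces at the leaves satisfies
\begin{equation}\label{eq:size}
|\Lambda|\le Q^{dL+2d^2},\qquad\mbox{while}\qquad \log|G|\ge e^{L/(2d)}\log Q.
\end{equation}
For a leaf $\omega$ let $\mu_\omega$ be the uniform probability on $V_\omega$. For the other nodes put $\mu_\omega=\E_H\mu_{(\omega,H)}$. These are probabilities on $\Lambda$. Write $\mu$ for the one at the root.

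\begin{co}\label{co:tree}
Let $\xi_k:\Lambda\to\R$ be such that the weights $\|\xi_k\|_{L_2(\nu)}$ are admissible for every probability $\nu$ on $\Lambda$. Then
\[
\int\sum_k\xi_k\phi_k\,d\mu\le\sum_k\|\xi_k\|_{L_2(\mu)}\|\phi_k\|_{L_2(V_0)}+CLQ^{-\theta/8}.
\]
\end{co}

\pf Put $a_k^\omega=\|\xi_k\|_{L_2(\mu_\omega)}$, and let $P_j$ be the average of $\sum_ka_k^\omega\|\phi_k\|_{L_2(V_\omega)}$ over the nodes of depth $j$. By the Cauchy--Schwarz inequality on each leaf, the left hand side is at most $P_L$. Since $(a_k^\omega)^2=\E_H(a_k^{(\omega,H)})^2$, Lemma \ref{lm:step} gives $P_{j+1}\le P_j+CQ^{-\theta/8}$. The sum on the right hand side is $P_0$.
\endpf

The last lemma places the characters of $G$ in a Banach space. For $L_p$ and $s=p'$ the formal identities of $L_\infty(G)$ into $L_p(G)\subset L_p$ and of $L_s(G)$ into $L_{p'}$ already have the stated properties. So in $L_p$ our subspace is simply the span of the Walsh functions $\chi_\gamma$, $\gamma\in\Lambda$.

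\begin{lm}\label{lm:place}
Let $W$ be a Banach space which fails cotype $s'$, and which either has nontrivial type or has no finite cotype. Then there is a finite family of pairs of linear maps $\alpha_\delta:\R^G\to W$, $\beta_\delta:\R^G\to W^*$ such that, for all $f\in\R^G$ and $\gamma\in V_0$,
\[
\E_\delta\|\alpha_\delta f\|^2\le C\|f\|_\infty^2,\qquad
\E_\delta\|\beta_\delta f\|^2\le C\|f\|_s^2,\qquad
\E_\delta\langle\beta_\delta\chi_\gamma,\alpha_\delta\chi_\gamma\rangle=1.
\]
\end{lm}

\pf If $W$ has no finite cotype, one pair is enough. Take vectors $x_b$, $b\in G$, such that $\alpha f=\sum f(b)x_b$ satisfies $\|f\|_\infty\le\|\alpha f\|\le2\|f\|_\infty$. Extend their coordinate functionals to $x_b^*\in W^*$ of norm at most one, and put $\beta f=\E_bf(b)x_b^*$.

Suppose now that $W$ has nontrivial type. For $y_1,\dots,y_M\in W^*$ write $[y_i]=(\E_\delta\|\sum\delta_iy_i\|^2)^{1/2}$, where $\delta\in\{-1,1\}^M$. Let $\tau_M$ be the best constant in $[y_i]\le\tau_M(\sum\|y_i\|^s)^{1/s}$. Since $W^*$ fails type $s$, we can fix $M$ with $\tau_M\ge2|G|$.

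Choose $y_i$ with $\sum\|y_i\|^s=1$ and $[y_i]\ge3\tau_M/4$. Fewer than $|G|$ of them satisfy $\|y_i\|^s>1/|G|$. Replace these by $0$; then still $[y_i]\ge\tau_M/4$. Give the index $i$ the weight $\|y_i\|^s$, and assign the indices one at a time to a point $b_i\in G$ whose total weight so far is smallest. Every point ends with weight at most $2/|G|$. Hence $[f(b_i)y_i]\le2\tau_M\|f\|_s$. Dividing all the $y_i$ by the number $[y_i]$, we get functionals $x_i^*$ with
\[
[x_i^*]=1,\qquad [f(b_i)x_i^*]\le8\|f\|_s.
\]
Choose $\Psi\in L_2(\{-1,1\}^M;W)$ of norm at most $2$ with $\E_\delta\langle\sum\delta_ix_i^*,\Psi(\delta)\rangle=1$, and put $x_i=\E_\delta\delta_i\Psi(\delta)$. Then $\sum\langle x_i^*,x_i\rangle=1$, and $\E_\delta\|\sum\delta_ix_i\|^2\le C$ by $K$-convexity. The maps
\[
\alpha_\delta f=\sum_i\delta_if(b_i)x_i,\qquad\beta_\delta f=\sum_i\delta_if(b_i)x_i^*
\]
have the three properties, the first one by the contraction principle.
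\endpf

We can now state and prove the lower bound.

\begin{thm}\label{thm:main}
{\rm(a)} Let $X$ have nontrivial type and fail cotype $q$ for some $q>2$; for instance, $X=L_p$ with $2<p<\infty$. Then there are $c>0$ and $n_0$ such that for all $n\ge n_0$ and $1\le K\le n^c$,
\[
\log m_X(n,K)\ge n^{c/\log(K\log n)}\log n.
\]
{\rm(b)} The same estimate holds for $k_X(n,K)$ if $X$ fails type $2-\e$ or fails cotype $2+\e$ for some $0<\e<1$, and $X$ has nontrivial type or the approximation property.
\end{thm}

If $X$ fails the approximation property, then $k_X(n,K)=\infty$ for each fixed $K$ and all large $n$. So (b) gives the statement about arbitrary Banach spaces made in the introduction.

\medskip
\pf In case (a) let $W=X$ and $s=q'$. In case (b), Theorems \ref{thm:pisier} and \ref{thm:cc} show that for some $1<s<2$ one of the spaces $W=X$, $W=X^*$ satisfies the assumptions of Lemma \ref{lm:place}. Put $\sigma=\frac1s-\frac12>0$. Let $m$ stand for $m_X(n,K)$ or $k_X(n,K)$ respectively; we may assume it is finite. We shall show that, whenever $Q$ and $L$ are such that $|\Lambda|\le n$,
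\begin{equation}\label{eq:main}
1\le C_0K\big(m|G|^{-\sigma}+LQ^{-\theta/8}\big),
\end{equation}
where $C_0\ge1$ depends only on $X$.

Take $\alpha_\delta,\beta_\delta$, $\delta\in\Delta$, from Lemma \ref{lm:place}, and put $R_\delta^2=\sum_{b\in G}\|\beta_\delta1_{\{b\}}\|^2$. For $e\in W$ with $\|e\|\le1$, orthogonality of the characters and the bound on $\beta_\delta$ give
\begin{equation}\label{eq:R}
\E_{\gamma\in V_0}\langle\beta_\delta\chi_\gamma,e\rangle^2=\sum_{b\in G}\langle\beta_\delta1_{\{b\}},e\rangle^2\le R_\delta^2,
\qquad\E_\delta R_\delta^2\le C|G|^{-2\sigma}.
\end{equation}

\medskip\noindent{\em Proof of (\ref{eq:main}) in case (a).}
For each $\delta$ the space $E_\delta={\rm span}\{\alpha_\delta\chi_\gamma:\gamma\in\Lambda\}$ has dimension at most $n$. Factor its inclusion as $u_\delta v_\delta$ through a space with a $1$-unconditional basis $(z_{\delta,k})_k$, where $\|v_\delta\|\le1$, $\|u_\delta\|\le K$ and ${\rm rank}\,u_\delta\le m$. We use the pairs $(\delta,k)$ as indices, and define $\xi_{\delta,k}$ and $\phi_{\delta,k}$ by
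\[
v_\delta\alpha_\delta\chi_\gamma=\sum_k\xi_{\delta,k}(\gamma)z_{\delta,k}\quad(\gamma\in\Lambda),\qquad
\phi_{\delta,k}(f)=|\Delta|^{-1}\langle\beta_\delta f,u_\delta z_{\delta,k}\rangle.
\]
For every $\gamma\in\Lambda$,
\begin{equation}\label{eq:one}
\sum_{\delta,k}\xi_{\delta,k}(\gamma)\phi_{\delta,k}(\gamma)=\E_\delta\langle\beta_\delta\chi_\gamma,\alpha_\delta\chi_\gamma\rangle=1.
\end{equation}

Let $\nu$ be a probability on $\Lambda$. With independent random signs $\eta_\gamma$, put
\[
w_\delta=\sum_k\|\xi_{\delta,k}\|_{L_2(\nu)}z_{\delta,k},\qquad
h_\eta=\sum_{\gamma\in\Lambda}\eta_\gamma\nu(\gamma)^{1/2}\chi_\gamma.
\]
Khintchine's inequality in each coordinate and unconditionality give
\[
\|w_\delta\|\le\sqrt2\,\E_\eta\|v_\delta\alpha_\delta h_\eta\|\le\sqrt2\,\E_\eta\|\alpha_\delta h_\eta\|.
\]
The space $L_2(\Delta;X)$ has finite cotype, with exponent and constant depending only on $X$. Apply Theorem \ref{thm:maurey} to the operator $f\mapsto(\alpha_\delta f)_\delta$, and then Khintchine's inequality at each point of $G$. We get
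\begin{equation}\label{eq:w}
\E_\delta\|w_\delta\|^2\le C\,\E_\eta\|h_\eta\|_{L_r(\lambda)}^2\le C\Big(\int\E_\eta|h_\eta|^rd\lambda\Big)^{2/r}\le C.
\end{equation}
By unconditionality again,
\[
\sum_{\delta,k}\|\xi_{\delta,k}\|_{L_2(\nu)}|\phi_{\delta,k}(f)|\le K\,\E_\delta\|w_\delta\|\|\beta_\delta f\|\le CK\|f\|_s.
\]
Thus Corollary \ref{co:tree} applies to the functionals $\phi_{\delta,k}/(CK)$. In view of (\ref{eq:one}) it says that
\begin{equation}\label{eq:root}
1\le\sum_{\delta,k}\|\xi_{\delta,k}\|_{L_2(\mu)}\|\phi_{\delta,k}\|_{L_2(V_0)}+CKLQ^{-\theta/8}.
\end{equation}

It remains to use the rank. Fix $\delta$. An Auerbach basis of the range of $u_\delta$ lets us write $u_\delta=\sum_{j\le m}z_j^*\otimes e_j$ with $\|z_j^*\|\le K$ and $\|e_j\|\le1$. By (\ref{eq:R}),
\[
\|\phi_{\delta,k}\|_{L_2(V_0)}\le|\Delta|^{-1}R_\delta\sum_{j\le m}|z_j^*(z_{\delta,k})|.
\]
So the sum in (\ref{eq:root}) is at most $mK\,\E_\delta R_\delta\|w_\delta\|$, where $w_\delta$ is formed with $\nu=\mu$. By (\ref{eq:R}) and (\ref{eq:w}) this is at most $CKm|G|^{-\sigma}$, which proves (\ref{eq:main}).

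\medskip\noindent{\em Proof of (\ref{eq:main}) in case (b).}
If $W=X$, let $T_\delta$ have norm at most $K$ and rank at most $m$, and fix the vectors $\alpha_\delta\chi_\gamma$, $\gamma\in\Lambda$. If $W=X^*$, the principle of local reflexivity allows us to assume that the $\beta_\delta$ take values in $X$. We then let $T_\delta$ be the adjoint of such an operator fixing the vectors $\beta_\delta\chi_\gamma$, $\gamma\in\Lambda$. In both cases put
\[
B(f_1,f_2)=\E_\delta\langle\beta_\delta f_2,T_\delta\alpha_\delta f_1\rangle,\qquad\kappa(\gamma)=B(\chi_\gamma,\chi_\gamma).
\]
Then $\kappa=1$ on $\Lambda$, and $|B(f_1,f_2)|\le CK\|f_1\|_\infty\|f_2\|_s$. The average of $B$ over simultaneous translations of $f_1$ and $f_2$ is $\sum_\gamma\kappa(\gamma)\hat f_1(\gamma)\hat f_2(\gamma)$. Hence
\[
\Big\|\sum_\gamma\kappa(\gamma)\hat f(\gamma)\chi_\gamma\Big\|_1\le CK\|f\|_s.
\]
So Corollary \ref{co:tree} applies, with index set $G$, to $\phi_b(\gamma)=\kappa(\gamma)\chi_\gamma(b)/(CK)$ and $\xi_b(\gamma)=\chi_\gamma(b)/|G|$. It gives
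\[
1\le\|\kappa\|_{L_2(V_0)}+CKLQ^{-\theta/8}.
\]
Let $(e_{\delta,j})_j$ be an Auerbach basis of the range of $T_\delta$. Then
\[
\kappa(\gamma)^2\le K^2\Big(\E_\delta\|\alpha_\delta\chi_\gamma\|\sum_j|\langle\beta_\delta\chi_\gamma,e_{\delta,j}\rangle|\Big)^2
\le CK^2m\,\E_\delta\sum_j\langle\beta_\delta\chi_\gamma,e_{\delta,j}\rangle^2.
\]
By (\ref{eq:R}), $\|\kappa\|_{L_2(V_0)}\le CKm|G|^{-\sigma}$, and (\ref{eq:main}) follows.

\medskip\noindent{\em Choice of $Q$ and $L$.}
Let $n\ge16$. Let $Q$ be the least power of $2$ with $Q^{\theta/8}\ge2C_0K\log n$, and let $L=\lfloor\log n/(2d\log Q)\rfloor$. Then $L\le\log n$ and
\begin{equation}\label{eq:L}
L+1\ge\frac{\log n}{2d\log Q}\ge\frac{\log n}{C\log(K\log n)}.
\end{equation}
If $c$ is small and $n_0$ is large, it follows that $L$ exceeds any prescribed constant for all $n\ge n_0$ and $K\le n^c$. In particular $L\ge2d$, so $|\Lambda|\le Q^{2dL}\le n$ by (\ref{eq:size}), and (\ref{eq:main}) holds. Since $C_0KLQ^{-\theta/8}\le1/2$, we get $m\ge|G|^\sigma/(2C_0K)\ge|G|^\sigma/Q$. By (\ref{eq:size}) and (\ref{eq:L}),
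\[
\log m\ge(\sigma e^{L/(2d)}-1)\log Q\ge\frac{\sigma e^{L/(2d)}-1}{2d(L+1)}\log n\ge e^{(L+1)/(4d)}\log n,
\]
where we used again that $L$ is large. Inserting (\ref{eq:L}), and decreasing $c$ if necessary, completes the proof.
\endpf

\end{document}
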